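\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\riem}{\hat{\mathbb C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ze}{\zeta}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Which Julia sets are computable]{On computability of Julia sets\\ with rotation domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Julia set of a rational map can fail to be computable only if the map has a Siegel disk or a Herman ring. We determine exactly when it does fail. For every rational map the Julia set is Turing equivalent, given the coefficients, to one real number: the total of the Brjuno sums of the rotation numbers. In particular, Diophantine rotation numbers never obstruct computability, and every computably enumerable degree is attained by a Julia set with a Herman ring.
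\end{abstract}
\maketitle

\section{Foreword}

A compact set is computable if some program draws it correctly at every resolution. Braverman and Yampolsky discovered that for certain Julia sets there is no such program \cite{BY1}. Together with Binder they located the source of the trouble: a rational map with neither a Siegel disk nor a Herman ring has a computable Julia set \cite{BBY1}. In \cite{BBY2} the same authors showed that a Siegel Julia set, even when computable, may take arbitrarily long to draw.

The hard examples in these papers belong to the family $P_\theta(z)=e^{2\pi i\theta}z+z^2$. They are made by inserting large entries into the continued fraction of $\theta$. The effect on the picture is read off from a theorem of Buff and Ch\'eritat \cite{BC}, which is special to this family. This leaves the basic question unanswered: \emph{which Julia sets are computable?} For $P_\theta$, the criterion of \cite{BBY1} trades it for another dynamical question, whether the size of the Siegel disk is computable. In higher degree several critical orbits compete for the boundary of a rotation domain, and one could expect new ways of hiding information in the picture. For Herman rings we know of no earlier non-computable example.

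Here we answer the question for all rational maps. It turns out that the critical orbits hide nothing. Once the coefficients are known, the Julia set carries exactly the same information as the total of the Brjuno sums of the rotation numbers.

The result is stated in \S\ref{sec:main}, and \S\ref{sec:outline} explains the idea of the proof. In \S\ref{sec:inside} we compute a rotation domain from its Brjuno sum. The estimate in the opposite direction, which is the main part of the work, occupies \S\ref{sec:tail}. The two are put together in \S\ref{sec:proof}.

\section{Introduction}

\subsection{Computability of sets and numbers}
We use the model of \cite{BBY2}; see \cite{BY2} for a full account. An \emph{oracle} for $x\in\CC$ answers a request $k\in\NN$ with a Gaussian rational within $2^{-k}$ of $x$. An oracle for a rational map $f$ consists of oracles for its coefficients. An oracle for a compact set $X\subset\riem$ answers with a finite set of Gaussian rationals at spherical Hausdorff distance less than $2^{-k}$ from $X$.

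\begin{defn}
A number or a compact set is \emph{computable from $f$} if there is a Turing machine which, given any oracle for $f$, acts as an oracle for that number or set. The Julia set $J(f)$ is \emph{computable} if it is computable from $f$.
\end{defn}

Computability from several objects is defined in the same way. The machine may depend on $f$, so finitely many rational numbers may be written into its program. We call them \emph{advice}. An open set is \emph{enumerable} if a machine lists disks with rational centers and radii whose union is that set.

\subsection{Statement of the Main Theorem}\label{sec:main}
For an irrational $\theta$ with convergents $p_n/q_n$, put
$$t_n=\frac{\log q_{n+1}}{q_n},\qquad T_\ell(\theta)=\sum_{n\ge\ell}t_n,\qquad B(\theta)=T_0(\theta).$$
Thus $B(\theta)$ is the Brjuno sum. Let $f$ be a rational map of degree at least $2$. It has finitely many cycles of \emph{rotation domains}, that is, of Siegel disks and Herman rings. Let $\theta_1,\dots,\theta_s$ be the rotation numbers of their first return maps, with signs chosen so that $\theta_i\in(0,1/2)$. Set
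$$B(f)=B(\theta_1)+\dots+B(\theta_s),$$
with $B(f)=0$ if $s=0$.

\begin{mainthm}
For every rational map $f$ of degree at least $2$, the number $B(f)$ is finite, and
\begin{itemize}
\item $J(f)$ is computable from $f$ and $B(f)$;
\item $B(f)$ is computable from $f$ and $J(f)$.
\end{itemize}
In particular, $J(f)$ is computable if and only if $B(f)$ is computable from $f$.
\end{mainthm}

The second assertion rests on an estimate in which computability is not mentioned. Let $N(\de)$ be the least $N$ such that $f^N$ fails to be injective on every spherical disk of radius $\de$ centered at a point of $J(f)$. It is finite because $J(f)$ is compact, any disk which meets $J(f)$ eventually covers it, and $f$ is not injective on $J(f)$.

\begin{thm}\label{thm:tail}
Let $\theta$ be one of the rotation numbers of $f$. There are $C,\alpha>0$ such that for all sufficiently small $\de>0$,
$$T_\ell(\theta)\le C\de^{\alpha}\qquad\text{whenever}\qquad q_\ell\ge\max\{N(\de),1/\de\}.$$
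\end{thm}

In words, the number of iterations needed to resolve the Julia set at scale $\de$ suffices to sum the Brjuno series with error $O(\de^\alpha)$. We record the following consequences.

\begin{cor}\label{cor:one}\
\begin{enumerate}
\item If all rotation numbers of $f$ are Diophantine, then $J(f)$ is computable.
\item Topologically conjugate rational maps with computable coefficients have Turing equivalent Julia sets.
\item $J(P_\theta)$, for irrational $\theta$, is computable if and only if $B(\theta)$ is infinite or is computable from $\theta$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:two}
The Turing degrees of Julia sets of rational maps with computable coefficients are exactly the computably enumerable degrees. Each of them is attained by a cubic rational map with a Herman ring and no Siegel disk. Each is also attained by a map $P_\theta$ with $\theta$ computable in polynomial time.
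\end{cor}

The Main Theorem gives no bound on running time. By \cite{BBY2} and \cite{DY}, arbitrarily high complexity occurs both with and without rotation domains.

\subsection{Rotation domains and the Brjuno condition}\label{sec:rot}
Brjuno \cite{Bru} proved that a germ with multiplier $e^{2\pi i\theta}$ is linearizable when $B(\theta)<\infty$. Yoccoz \cite{Yoc} proved the converse for $P_\theta$. Douady conjectured that the converse holds for all rational maps, and Dudko, Luo and Zhang \cite{DLZ} have recently obtained it for polynomials by means of pseudo-Siegel bounds. Theorem \ref{thm:tail} includes the finiteness of $B(\theta)$, and its proof is independent of these works. Finiteness alone says nothing about computability, however. What we need is the explicit rate.

The papers \cite{BY1,BBY2} use Yoccoz's version $\Phi$ of the Brjuno sum. The $n$-th terms of $\Phi$ and $B$ differ by $O((1+\log q_n)/q_n)$. Hence the difference of the two series is computable from $\theta$, and $\Phi$ may replace $B$ in the Main Theorem and its corollaries. The values of such sums at computable points are studied in \cite{BY2,SY}.

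The closest earlier result is that $J(P_\theta)$ is computable if and only if the conformal radius $r(\theta)$ of the Siegel disk is \cite{BBY1}. By \cite{BC}, the function $\Phi+\log r$ has a continuous extension to $\RR$. If this extension is computable, part (3) of Corollary \ref{cor:one} follows. Its computability would be a consequence of the H\"older conjecture of Marmi, Moussa and Yoccoz \cite{MMY}, which is proved in \cite{CC} for rotation numbers of high type. Quadratic examples with a computable parameter, and conditionally with a polynomial-time parameter, were constructed in \cite{BY2,BY3}. We make no use of the function $\Phi+\log r$.

We shall need Sullivan's theorem and the classification of Fatou components \cite{Mil}. We also use Shishikura's inequality \cite{Shi}: the number of non-repelling cycles plus twice the number of cycles of Herman rings is at most $2\deg f-2$. For $\theta\in(0,1/2)$, writing $\|\cdot\|$ for the distance to the nearest integer, we have $q_1\ge2$, $q_{n+2}\ge2q_n$, and
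\begin{equation}\label{eq:cf}
\|q_n\theta\|<1/q_{n+1},\qquad \|l\theta\|>1/(2q_n)\quad\text{for }0<|l|<q_n.
\end{equation}

In \S\ref{sec:inside} and \S\ref{sec:tail} we consider one periodic rotation domain $\Delta$, normalized as follows. We replace $f$ by the first return iterate, so that $f(\Delta)=\Delta$. Since $f$ is injective on $\Delta$, another Fatou component is mapped onto $\Delta$. We place $\infty$ in it by a M\"obius map with Gaussian rational coefficients. Then for some $R>0$
\begin{equation}\label{eq:norm}
\Delta\subset D(0,R),\qquad f(\riem\setminus D(0,R))\subset\Delta,
\end{equation}
where $D(z,\rho)$ is the open Euclidean disk. Passing to an iterate does not increase $N(\de)$, and the change of coordinate affects $\de$ by a bounded factor. So Theorem \ref{thm:tail} is insensitive to the normalization.

\subsection{Outline of the argument}\label{sec:outline}
To draw $J(f)$ one has to exhaust the rotation domains from inside. A bound on $T_\ell(\theta)$ tells us how good an approximate linearization must be in order to guarantee a true one. We can then search for such approximations.

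For the converse, let $W_n$ be the set where the derivative of $f^{q_n}$ is close to $1$. We measure its size by an extremal distance $m(W_n)$, and show that a large term $t_n$ forces this size to drop by a definite multiple of $t_n$. The reason is that $f^{q_n}$, despite its enormous degree, has only $O(q_n)$ critical values. This limits the number of its fixed points in the region where it is close to the identity. Consequently $|f^{q_n}(z)-z|$ can decay by a factor $e^{-A}$ only across a region of extremal width at least $cA/q_n$. On the bulk of $W_{n+1}$ it has decayed by a power of $q_{n+1}$, which gives the drop.

Adding up the drops, we bound the tail of the Brjuno series by the excess of $m(W_n)$ over $m(\Delta)$. Once $q_n\ge N(\de)$, the set $W_n$ can leave $\Delta$ only through channels of width $O(\de)$, and this excess is small.

\section{Computing a Rotation Domain from the Brjuno Sum}\label{sec:inside}

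For a strip $S=\{a<\im\ze<b\}$ write $S^\sigma=\{a+\sigma<\im\ze<b-\sigma\}$. The next lemma is of the same kind as the local linearization theorems of R\"ussmann \cite{Rus} and Risler \cite{Ris}, and the method is the usual Newton iteration. We give the proof because the constants must be explicit.

\begin{lem}\label{lem:kam}
Let $\ell\ge1$ and $T_\ell(\theta)\le T<\infty$. Let $G$ be holomorphic in $S$, commute with $\ze\mapsto\ze+1$, and satisfy $|G(\ze)-\ze-\theta|\le(2q_\ell)^{-10}$. Suppose that some forward orbit $(\ze_j)$ of $G$ lies in $S^{200T}$ and satisfies $\ze_j/j\to\theta$. Then every orbit starting in $S^{200T}$ stays in $S$.
\end{lem}

\begin{proof}
Put $\ve_0=(2q_\ell)^{-10}\le2^{-20}$ and $\ve_{k+1}=\ve_k^{3/2}$. Let $n(k)\ge\ell$ be the largest $n$ with $(2q_n)^{10}\le1/\ve_k$, and set
$$Q_k=q_{n(k)},\qquad\sigma_k=\frac{\log(1/\ve_k)}{Q_k}\ge2\ve_k^{1/10}.$$
The numbers $\log(1/\ve_k)$ form a geometric progression with ratio $3/2$. Those with $n(k)=n$ are smaller than $20\log q_{n+1}$. Hence $\sum\sigma_k\le60T$. Let $S_0=S$ and $S_{k+1}=S_k^{2\sigma_k}$. All these strips contain $S^{120T}$.

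Starting with $G_0=G$, we construct periodic functions $g_k$ on $S_k$ with $|g_k|\le\ve_k$, such that $G_k=\id+\theta+g_k$ is conjugate to $G_{k+1}$ by a map moving points by at most $\sigma_k$. The given orbit will therefore correspond to an orbit of $G_k$ in $S^{140T}$ with mean displacement $\theta$.

We describe one step, omitting the index $k$ from $g,\ve,Q,\sigma$. Let $\hat g(l)$ be the Fourier coefficients of $g$, and put
$$u(\ze)=\sum_{0<|l|<Q}\frac{\hat g(l)e^{2\pi il\ze}}{e^{2\pi il\theta}-1},\qquad 
w(\ze)=\sum_{|l|\ge Q}\hat g(l)e^{2\pi il\ze}.$$
Each Fourier term of $g$ is bounded by $\ve$ on $S_k$, and by $\ve e^{-2\pi|l|\sigma}$ on $S_k^\sigma$. Using \eqref{eq:cf} we get
$$|u|\le\ve Q^2\le\ve^{4/5},\quad|u'|\le2\pi\ve Q^3\le\ve^{7/10}\quad\text{on }S_k,$$
$$|w|\le\ve^2,\quad|g'|\le\ve/\sigma\le\ve^{9/10}\quad\text{on }S_k^\sigma.$$
So $H_k=\id+u$ is injective on $S_k$, and its image contains $S_k^\sigma$. The map $G_{k+1}=H_k^{-1}\circ G_k\circ H_k=\id+\theta+g_+$ is defined on $S_{k+1}$, and
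$$g_+(\ze)-\hat g(0)=\big[g(\ze+u(\ze))-g(\ze)\big]+w(\ze)+\big[u(\ze+\theta)-u(\ze+\theta+g_+(\ze))\big].$$
This gives first $|g_+|\le2\ve$, and then $|g_+-\hat g(0)|\le4\ve^{17/10}$. The mean of $g_+$ along the distinguished orbit is zero, so $|\hat g(0)|\le4\ve^{17/10}$ as well. Thus $|g_+|\le8\ve^{17/10}\le\ve^{3/2}$, and the step is complete.

A point of $S^{200T}$ is carried into $S^{140T}$ by $H_{k-1}^{-1}\circ\dots\circ H_0^{-1}$. From there its $G_k$-orbit stays in $S^{120T}$ for $\lfloor20T/\ve_k\rfloor$ steps. So its $G$-orbit stays in $S$ at least that long, and $k$ is arbitrary.
\end{proof}

Now let $\Delta$ be normalized as in \eqref{eq:norm}. Fix a Gaussian rational $z_0\in\Delta$, different from the center if $\Delta$ is a Siegel disk. There is a horizontal strip or half-plane $\Sigma\supset\RR$ and a holomorphic covering $\psi$ from $\Sigma$ onto $\Delta$ (minus the center), of period $1$, such that
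$$\psi(0)=z_0,\qquad\psi(\ze+\theta)=f(\psi(\ze)).$$

\begin{lem}\label{lem:theta}
The number $\theta$ and the function $\psi|_\RR$ are computable from $f$.
\end{lem}

\begin{proof}
Choose a Gaussian rational $b$ enclosed by the Jordan curve $\gamma=\psi(\RR)$. Write $\psi(x)-b=\exp(\pm2\pi i(x+p(x)))$ with $p$ continuous and periodic. The formula $\omega(\psi(x))=\theta+p(x+\theta)-p(x)$ defines on $\gamma$ a continuous branch $\omega$ of
$$\pm\frac1{2\pi i}\log\frac{f(z)-b}{z-b}.$$
A finite amount of advice specifies this branch. The average of $\omega$ over the first $k$ points of the orbit of $z_0$ is within $2\max|p|/k$ of $\theta$. So $\theta$ is computable. Finally, $\psi(j\theta)=f^j(z_0)$, the points $j\theta$ are dense modulo $1$, and a Lipschitz constant of $\psi|_\RR$ can be given as advice.
\end{proof}

Since $\theta$ is irrational, the denominators $q_n$ are computable from $f$ as well.

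\begin{lem}\label{lem:enum}
Given $f$ and rational bounds $T^{(\ell)}\ge T_\ell(\theta)$ tending to $0$, one can enumerate an open subset of the Fatou set which contains $\Delta$.
\end{lem}

\begin{proof}
A \emph{certificate} consists of an index $\ell\ge1$, a strip $S$ with rational sides, a rational $\mu>0$, and a trigonometric polynomial $P$ of period $1$ with Gaussian rational coefficients. With $\ve=(2q_\ell)^{-10}$ and $T=T^{(\ell)}$, we require that
\begin{itemize}
\item[(a)] $\RR\subset S^{200T+\ve}$;
\item[(b)] $|P'|>\mu$ and $4\ve|P''|<\mu$ on the closed $2\ve$-neighborhood of $S$;
\item[(c)] $|f(P(\ze))-P(\ze+\theta)|<\ve\mu/2$ on $\overline S$, and $|\psi-P|<\ve\mu/2$ on $\RR$.
\end{itemize}
These are strict inequalities between computable continuous functions on sets that are compact modulo $1$. So the certificates can be listed.

By (b), for $\ze\in\overline S$ the map $P$ is injective on $D(\ze,2\ve)$, and $P(D(\ze,\ve))$ contains $D(P(\ze),\ve\mu/2)$. By (c), there is then a unique $G(\ze)\in D(\ze+\theta,\ve)$ with $P(G(\ze))=f(P(\ze))$. The map $G$ is holomorphic in $S$ and commutes with the unit translation. Likewise there is a unique $\ze_j\in D(j\theta,\ve)$ with $P(\ze_j)=f^j(z_0)$. The points $G(\ze_j)$ and $\ze_{j+1}$ lie in $D((j+1)\theta,2\ve)$ and have the same image under $P$, so they coincide.

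Lemma \ref{lem:kam} now applies. It shows that the iterates of $f$ are uniformly bounded on $P(S^{200T})$, which therefore lies in the Fatou set. For each certificate we enumerate the disks $D(P(\ze),\ve\mu/2)$, where $\ze$ is rational and $D(\ze,\ve)\subset S^{200T}$.

It remains to see that $\Delta$ is covered. Given $\ze_*\in\Sigma$, choose a strip $S$ containing $0$ and $\ze_*$ with $\overline S\subset\Sigma$. Choose $\mu<\min_{\overline S}|\psi'|$. For large $\ell$, conditions (a)--(c) hold with $\psi$ in place of $P$, and $\ze_*\in S^{200T+2\ve}$. They persist for a sufficiently good approximation $P$ of $\psi$, and then $\psi(\ze_*)$ lies in one of the listed disks. A small disk about the center of a Siegel disk is added as advice.
\end{proof}

\section{Bounding the Tail of the Brjuno Sum}\label{sec:tail}

In this section we prove Theorem \ref{thm:tail}. We keep the normalization \eqref{eq:norm} and fix a closed round disk $K\subset\Delta$. The letters $c,C$ denote positive constants which may change from line to line but depend only on $f$, $\Delta$ and $K$. Put
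$$F_n=f^{q_n},\qquad V_n(z)=F_n(z)-z,$$
$$W_n=\{z\in\CC:\ F_n(z)\ne\infty,\ |V_n'(z)|<1/10\},\qquad r_n(z)=\dist(z,\CC\setminus W_n).$$
By \eqref{eq:norm} we have $|F_n|<R$ outside $D(0,R)$. Cauchy's estimate then gives $W_n\subset D(0,3R)$. Since $f$ is conjugate to a rotation on $\Delta$, for each compact $X\subset\Delta$ we have
\begin{equation}\label{eq:core}
\sup\nolimits_X|V_n|\le C_X/q_{n+1}.
\end{equation}
In particular $X\subset W_n$ for large $n$. Fix $\rho_0>0$ so that the closed $\rho_0$-neighborhood of $K$ lies in $\Delta$. From now on $n$ is so large that this neighborhood lies in $W_n$.

For $\de<\rho_0$, let $W_n^\de$ be the component of $\{r_n>\de\}$ which contains $K$. Note that
\begin{equation}\label{eq:inj}
f^k\text{ is injective on }D(z,\de)\text{ for all }z\in W_n^\de\text{ and }k\le q_n.
\end{equation}
Indeed $F_n$ is injective there, because $|F_n'-1|<1$ on a convex set.

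For a bounded open set $\Omega\supset K$, define $m(\Omega)$ by
$$\frac1{m(\Omega)}=\inf\int|\nabla\varphi|^2\,dA.$$
The infimum is over Lipschitz functions $\varphi$ with compact support in $\Omega$ and $\varphi=1$ on $K$; we call these \emph{admissible}. The quantity $m(\Omega)$ increases with $\Omega$. Thus $m(W_n)\le C$, and by \eqref{eq:core}
\begin{equation}\label{eq:liminf}
\liminf_{n\to\infty}m(W_n)\ge m(\Delta).
\end{equation}

\subsection{The complement of $W_n$ is thick}
The proof of the first lemma is in the spirit of the argument by which Ma\~n\'e and da Rocha \cite{MdR} show that Julia sets are uniformly perfect.

\begin{lem}\label{lem:annulus}
There are $M>1$ and $\rho_1>0$, independent of $n$, with the following property. If $\rho\le\rho_1$ and $W_n$ contains the annulus $\{\rho/2\le|z-a|\le M\rho\}$, then $W_n$ contains $D(a,M\rho)$.
\end{lem}

\begin{proof}
In this proof diameters are measured on the unit sphere. Let $L\ge1$ be a Lipschitz constant of $f$, and put $d_1=1/(10L)$ and $d_0=d_1/L$. Choose $M$ so that every annulus of modulus $(\log M)/2\pi$ has a complementary component of diameter less than $d_0$. Choose $\rho_1$ so that closed Euclidean disks of radius $\rho_1$ have diameter at most $d_1$.

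Any two points $z,z'$ of the given annulus are joined in it by a path of length at most $\pi|z-z'|$. As $|V_n'|<1/10$ there, $F_n$ is injective on the annulus, and so is $f^k$ for $k\le q_n$.

Let $X_0=\overline{D(a,\rho)}$. We show by induction on $k\le q_n$ that $f^k$ maps $X_0$ homeomorphically onto a closed Jordan domain $X_k$ with $\diam X_k\le d_1$. Suppose this holds for some $k<q_n$. The annulus $A_k=f^k(\{\rho<|z-a|<M\rho\})$ has two complementary components, $X_k$ and a continuum $Y_k$. The map $f$ is injective on $A_k$ and has degree at least $2$, so $f(X_k)\cup f(Y_k)=\riem$. Since $\diam f(X_k)\le1/10$, it follows that $\diam Y_k\ge1/L>d_0$. By the choice of $M$ we get $\diam X_k<d_0$, and hence $\diam f(X_k)\le d_1$.

The boundary of $f(X_k)$ lies in the Jordan curve $f(\partial X_k)$. So $f(X_k)$ is one of the two closed domains bounded by this curve. The map $f$ is proper between the interiors and injective on $\partial X_k$, so it has degree one. This completes the induction.

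Thus $F_n$ is injective on $X_0$, and $F_n'$ has no zeros there. The winding number of $F_n'$ along $\partial X_0$ is zero, so there are no poles either. The maximum principle applied to $V_n'$ gives $X_0\subset W_n$.
\end{proof}

\begin{lem}\label{lem:trim}
There is $\kappa\in(0,1]$ such that $m(W_n^\de)\ge m(W_n)-C\de^\kappa$ for all $\de<\rho_0$.
\end{lem}

\begin{proof}
Let $X=\riem\setminus W_n$. By Lemma \ref{lem:annulus}, every annulus $\{\rho/2\le|z-a|\le M\rho\}$ with $a\in X$ and $\rho\le\rho_1$ meets $X$. Also $X$ contains the exterior of $D(0,3R)$. So $X$ is uniformly perfect, with a bound independent of $n$. By Pommerenke's theorem \cite{Pom}, the logarithmic capacity of $X\cap\overline{D(a,\rho)}$ is at least $c\rho$ for all finite $a\in X$ and $\rho\le\rho_0$.

It follows that Brownian motion started in $D(a,\rho)$ meets $X$ before leaving $D(a,4\rho)$ with probability at least $c$; see \cite{GM}. Applying this on successive scales we obtain the following. If $0\le h\le1$ is continuous and subharmonic in $D(a,\rho_0)$ and vanishes on $X$, then
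\begin{equation}\label{eq:holder}
h(z)\le C|z-a|^\kappa.
\end{equation}

Take a smoothly bounded open set $\Omega$ with $K\subset\Omega\Subset W_n$. Let $h$ be the continuous function which is $1$ on $K$, is $0$ outside $\Omega$, and is harmonic in $\Omega\setminus K$. It is subharmonic off $K$ and has energy $1/m(\Omega)$. By \eqref{eq:holder}, $h\le s:=C\de^\kappa$ wherever $r_n\le\de$. We may assume $s<1$. Every component of $\{h>s\}$ meets $K$, so $\{h>s\}\subset W_n^\de$.

For $s<s'<1$, the function $(h-s')_+/(1-s')$ is admissible for $W_n^\de$. By Green's formula its energy is $1/((1-s')m(\Omega))$. Hence $m(W_n^\de)\ge(1-s)m(\Omega)$. Now let $\Omega$ exhaust $W_n$ and recall that $m(W_n)\le C$.
\end{proof}

\subsection{Counting with critical values}
The next lemma is where the finiteness of the critical set enters. As in the finiteness theorems for Kleinian groups, the count is made by hyperbolic area.

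\begin{lem}\label{lem:area}
There is $\eta\in(0,1/20)$, independent of $n$, such that every connected open set $O$ with
$$K\subset O\subset\{z\in W_n:\ |V_n(z)|<\eta\,r_n(z)\}$$
satisfies $\int_Or_n^{-2}\,dA\le Cq_n$.
\end{lem}

\begin{proof}
Let $E_n$ consist of the critical values of $F_n$ and the points $0,1,\infty,F_n(\infty)$. A critical value of $F_n$ is one of the first $q_n$ images of a critical point of $f$, so $\#E_n\le Cq_n$. Let $\lambda_n$ be the density of the hyperbolic metric of $\riem\setminus E_n$, with $\lambda_n=\infty$ on $E_n$. The total area of this metric is $2\pi(\#E_n-2)$. So it suffices to find $\eta$ such that $\lambda_nr_n\ge\eta$ on every set $O$ as in the statement.

Suppose there is none. Then there are $\eta_i\to0$, indices $n_i$, corresponding sets $O_i$, and points $z_i\in O_i$ with $\lambda_{n_i}(z_i)\,r_{n_i}(z_i)\to0$. Put $s_i=r_{n_i}(z_i)$. Since $0,1,\infty\in E_n$, the densities $\lambda_n$ are bounded below on $D(0,3R)$. Therefore $s_i\to0$. Pass to the coordinate $\ze=(z-z_i)/s_i$, and write $\tilde F_i,\tilde E_i,\tilde W_i$ for the rescaled objects. The set $\tilde W_i$ contains the open unit disk but not the closed one.

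As $O_i$ is connected and contains $K$, for large $i$ it contains a path in $\{|\ze|\le1/2\}$ from $0$ to the circle $|\ze|=1/2$. On this path $|\tilde F_i-\id|\le2\eta_i$. Also $|\tilde F_i'-1|<1/10$ on the unit disk. So the functions $\tilde F_i-\id$ form a normal family there, and any limit has a zero on each circle $|\ze|=\rho\le1/2$. Hence $\tilde F_i\to\id$ locally uniformly on the unit disk.

Passing to a subsequence, assume that the sets $\tilde E_i$ converge in the Hausdorff metric. The limit cannot contain two finite points, since the rescaled hyperbolic density at $0$ would then be bounded below. So the limit is contained in $\{v,\infty\}$ for some $v\in\CC$.

Near a point $\ze_0\ne v$ of the unit disk, $\tilde F_i$ has an inverse branch converging to the identity. Join $\ze_0$ to an arbitrary $\ze\in\CC\setminus\{v\}$ by a finite chain of disks whose closures avoid $v$. For large $i$ these disks avoid $\tilde E_i$. The branch therefore continues along the chain, and is finite and univalent on each disk. By Koebe's theorem and the identity principle, it converges to the identity on each disk in turn. Thus $\tilde F_i\to\id$ locally uniformly on $\CC\setminus\{v\}$.

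Fix $\rho>|v|+1$. For large $i$ the annulus $\{\rho/2\le|\ze-v|\le M\rho\}$ lies in $\tilde W_i$, and $s_i\rho\le\rho_1$. By Lemma \ref{lem:annulus}, $\tilde W_i$ contains the closed unit disk. This is a contradiction.
\end{proof}

We fix this value of $\eta$.

\begin{lem}\label{lem:energy}
Let $A\ge1$. Let $\Omega$ be a connected open set with $K\subset\Omega\subset W_n$, on which $|V_n|\le e^{-A}\eta\,r_n$. Then
$$m(W_n)\ge m(\Omega)+cA/q_n.$$
\end{lem}

\begin{proof}
Write $V=V_n$ and $r=r_n$. Let $O\supset\Omega$ be the component of $\{z\in W_n:|V|<\eta r\}$ containing $K$. We first check that $O\Subset W_n$. If points $z\in O$ accumulated at $\sigma\in\partial W_n$, we would have $V(\sigma)=0$ and $|V'(\sigma)|=1/10$. For $z$ near $\sigma$ this gives $|V(z)|\ge|z-\sigma|/20\ge r(z)/20$, contrary to $\eta<1/20$. In particular $|V|=\eta r$ on $\partial O$.

For $a\ge1$ define
$$\varphi_a=\min\Big\{a,\ \log\frac{\eta r}{|V|}\Big\}\ \text{ on }O,\qquad\varphi_a=0\ \text{ elsewhere}.$$
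This is a Lipschitz function with compact support in $W_n$. Its gradient equals $\nabla\log r-\nabla\log|V|$ almost everywhere on $Z_a=\{0<\varphi_a<a\}$, and vanishes almost everywhere off $Z_a$. Let $\nu$ be the number of zeros of $V$ in $O$, with multiplicity. Since $\varphi_a=a$ near each of them,
\begin{equation}\label{eq:green}
-\int\nabla\varphi_a\cdot\nabla\log|V|\,dA=2\pi a\nu.
\end{equation}

The function $r$ is $1$-Lipschitz, so $|\nabla\log r|\le1/r$. On $Z_1$ we have $|V|\ge\eta r/e$ and $|V'|<1/10$, so $|\nabla\log|V||\le C/r$ there. Taking $a=1$ in \eqref{eq:green} and using Lemma \ref{lem:area}, we find that $\nu\le Cq_n$. Taking $a=A$, we find that
\begin{align*}
\int|\nabla\varphi_A|^2\,dA&=2\pi A\nu+\int\nabla\varphi_A\cdot\nabla\log r\,dA\\
&\le2\pi A\nu+\frac12\int|\nabla\varphi_A|^2\,dA+\frac12\int_O\frac{dA}{r^2}.
\end{align*}
Hence $\varphi_A/A$ has energy $e_2\le Cq_n/A$. It equals $1$ on $\Omega$.

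Let $\varphi$ be admissible for $\Omega$, with energy $e_1$. The gradients of $\varphi$ and $\varphi_A$ are supported on disjoint sets. So the function $(e_2\varphi+e_1\varphi_A/A)/(e_1+e_2)$, which is admissible for $W_n$, has energy $(1/e_1+1/e_2)^{-1}$. The lemma follows on optimizing over $\varphi$.
\end{proof}

\subsection{Passing from one denominator to the next}
We must show that $V_n$ is very small on the bulk of $W_{n+1}$. Along a chain of disks, the three circles theorem would lose a power at each step, which is too much. The injectivity of many iterates of $F_n$ lets us lose only a constant factor.

\begin{lem}\label{lem:harnack}
There is an absolute constant $\ve\in(0,1/8)$ with the following property. Let $F$ be a rational map such that $F^a$ is injective on $D(z,\de)$. Let $|z'-z|\le\de/4$ and $\ve/a\le\beta\le\ve$. If $|F-\id|\le\beta\de$ on $D(z',\de/4)$, then $|F-\id|\le(\beta/\ve)\de$ on $D(z,\de/4)$.
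\end{lem}

\begin{proof}
Rescale so that $z=0$ and $\de=1$. If injective meromorphic functions on the unit disk converge to the identity on a subdisk, then outside that subdisk they omit a fixed open set. By normality they converge to the identity locally uniformly on the whole disk. So we can choose $\ve$ such that an injective meromorphic $H$ on the unit disk with $|H-\id|\le\ve$ on some $D(z',1/8)$, $|z'|\le1/4$, satisfies
\begin{equation}\label{eq:near}
|H-\id|\le1/8\quad\text{and}\quad|H'-1|\le1/2\qquad\text{on }D(0,1/2).
\end{equation}

Let $k=\lfloor\ve/\beta\rfloor$, so that $\ve/(2\beta)\le k\le a$. An orbit starting in $D(z',1/8)$ moves by at most $\beta$ at each of its first $k$ steps. Hence \eqref{eq:near} holds for $H=F^j$, $0\le j\le k$. The average $\Lambda=\frac1k\sum_{j=0}^{k-1}F^j$ then satisfies $|\Lambda'-1|\le1/2$ on $D(0,1/2)$. For $|x|<1/4$ we conclude that
$$|F(x)-x|\le2|\Lambda(F(x))-\Lambda(x)|=\frac2k|F^k(x)-x|\le\frac1{4k}\le\frac\beta\ve.\qedhere$$
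\end{proof}

Call an index $n$ \emph{large} if $t_n\ge q_n^{-1/4}$, that is, if $\log q_{n+1}\ge q_n^{3/4}$.

\begin{lem}\label{lem:drop}
There is $n_0$ such that for every large index $n\ge n_0$ and every $n'>n$,
$$m(W_n)\ge m(W_{n'})+c\,t_n-Cq_n^{-\kappa/4}.$$
\end{lem}

\begin{proof}
Put $\de=q_n^{-1/4}$, $\Omega=W_{n'}^\de$ and $a=\lfloor q_{n+1}/q_n\rfloor$. By \eqref{eq:inj}, the map $F_n^a$ is injective on $D(z,\de)$ for every $z\in\Omega$.

Fix $z_*\in K$ and let $\beta_0=q_n^2/q_{n+1}$. If $n_0$ is big enough, then $\beta_0\ge\ve/a$, and by \eqref{eq:core} we have $|V_n|\le\beta_0\de$ on $D(z_*,\de/4)$. The set $\Omega$ is connected and meets at most $C\de^{-2}$ squares of a grid of mesh $\de/12$. So any $z\in\Omega$ is joined to $z_*$ by a chain of at most $C\de^{-2}=Cq_n^{1/2}$ points of $\Omega$, with consecutive distances at most $\de/4$. Because $n$ is a large index,
$$\beta_0\,\ve^{-Cq_n^{1/2}}\le q_{n+1}^{-2/3}\le\ve.$$
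We may therefore apply Lemma \ref{lem:harnack} at every link of the chain. It gives $|V_n|\le q_{n+1}^{-2/3}\de$ on $D(z,\de/4)$.

By Cauchy's estimate $D(z,\de/8)\subset W_n$. Hence $r_n(z)\ge\de/8$, and
$$|V_n(z)|\le8q_{n+1}^{-2/3}r_n(z)\le q_{n+1}^{-1/2}\eta\,r_n(z)\qquad\text{for all }z\in\Omega.$$
Lemma \ref{lem:energy} with $A=\frac12\log q_{n+1}$ yields $m(W_n)\ge m(\Omega)+ct_n$. Lemma \ref{lem:trim} yields $m(\Omega)\ge m(W_{n'})-C\de^\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
By the remark following \eqref{eq:norm}, we may take $N(\de)$ to refer to Euclidean disks in the present coordinate. Let $q_\ell\ge\max\{N(\de),1/\de\}$, with $\de<\rho_0$ so small that $\ell\ge n_0$.

For $n\ge\ell$, property \eqref{eq:inj} shows that $W_n^\de$ contains no point of $J(f)$. This set is connected and contains $K$, so it lies in $\Delta$. By Lemma \ref{lem:trim},
\begin{equation}\label{eq:excess}
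m(W_n)\le m(\Delta)+C\de^\kappa\qquad\text{for all }n\ge\ell.
\end{equation}

Let $n_1<n_2<\dots$ be the large indices which are at least $\ell$, if there are any. Apply Lemma \ref{lem:drop} to the pairs $(n_1,n_2),\dots,(n_{j-1},n_j)$ and to $(n_j,n')$, and add the results. As the denominators grow at least geometrically,
$$c\,(t_{n_1}+\dots+t_{n_j})\le m(W_{n_1})-m(W_{n'})+Cq_\ell^{-\kappa/4}.$$
Let $n'\to\infty$. By \eqref{eq:liminf} and \eqref{eq:excess}, the sum of $t_n$ over all large $n\ge\ell$ is at most $C\de^\kappa+Cq_\ell^{-\kappa/4}$. The remaining indices contribute at most $\sum_{n\ge\ell}q_n^{-1/4}\le Cq_\ell^{-1/4}$. Since $q_\ell\ge1/\de$, we obtain $T_\ell(\theta)\le C\de^{\kappa/4}$.
\end{proof}

\section{Proving the Main Theorem}\label{sec:proof}

Theorem \ref{thm:tail} shows that $B(f)<\infty$. By Lemma \ref{lem:theta}, all terms of the series $B(\theta_i)$ are computable from $f$.

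\subsection*{From the Julia set to the Brjuno sum}
Given a small rational $\de$, use the oracle for $J(f)$ to find a finite set $Z$ within Hausdorff distance $\de/4$ of $J(f)$. For $z\in Z$, the disk of radius $\de/2$ about $z$ meets $J(f)$. So some iterate of $f$ is not injective on it. We can find such an iterate by searching for two disjoint subdisks on which it takes a common value, since the argument principle verifies this in finite time.

Let $N$ be the largest of the exponents found. Every disk of radius $\de$ centered on $J(f)$ contains one of the disks just examined, so $N\ge N(\de)$. Now add up those terms of the series $B(\theta_i)$ for which $q_n<\max\{N,1/\de\}$. By Theorem \ref{thm:tail} the result is within $C\de^\alpha$ of $B(f)$. Rational values of $C$ and $\alpha$, and the range of admissible $\de$, are supplied as advice. Thus $B(f)$ is computable from $f$ and $J(f)$.

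\subsection*{From the Brjuno sum to the Julia set}
Subtracting partial sums from $B(f)$, we obtain rational upper bounds for the tails $T_\ell(\theta_i)$ which tend to zero. By Lemma \ref{lem:enum} we can enumerate an open subset of the Fatou set containing one domain from each cycle of rotation domains.

The other periodic components are treated as in \cite{BBY1}. For an attracting cycle, a small trapping disk is given as advice. At a parabolic point, which we may assume finite, write a suitable iterate as
$$f^p(z)=z+b(z-z_1)^{k+1}+\dots,\qquad b\ne0.$$
The point $z_1$ is a simple zero of the $k$-th derivative of $f^p-\id$, so $z_1$ and $b$ are computable from $f$. For a large integer $L$, given as advice, the petals $\{\operatorname{Re}(-1/(b(z-z_1)^k))>L\}$ lie in the Fatou set, and every orbit in the parabolic basin enters them.

By Sullivan's theorem, the iterated preimages of all these open sets fill the Fatou set. So the Fatou set is enumerable. On the other hand, a repelling periodic point is computable from $f$, and its iterated preimages are dense in $J(f)$. So we can also list the rational disks which meet $J(f)$.

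To draw $J(f)$ with precision $\de$, cover the sphere by finitely many closed disks of radius $\de/4$. For each of them, wait until either it is covered by the enumerated Fatou set, or the concentric disk of radius $\de/2$ is found to meet $J(f)$. One of these must happen. The centers of the disks of the second kind form the required approximation. The Main Theorem is proved.\qed

\begin{proof}[Proof of Corollary \ref{cor:one}]
For a Diophantine number, $\log q_{n+1}\le C(1+\log q_n)$. The Brjuno series then converges at a known rate, which gives (1). A topological conjugacy preserves rotation domains, and preserves their rotation numbers up to sign. This gives (2). For (3), suppose first that $B(\theta)<\infty$. Then $P_\theta$ has a Siegel disk at $0$ and no other cycle of rotation domains, so $B(P_\theta)=B(\theta)$ after normalizing the sign of $\theta$. If $B(\theta)=\infty$, then $0$ is a Cremer point, there are no rotation domains, and $B(P_\theta)=0$.
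\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
If the coefficients of $f$ are computable, then $B(f)$ is the limit of a nondecreasing computable sequence. Its degree, which is the degree of $J(f)$, is therefore computably enumerable.

Conversely, let a machine list a set $\mathcal A\subset\NN$ without repetitions, at most one element per step. Following the idea of \cite{BY2}, we encode $\mathcal A$ in the partial quotients of a number $\theta$. Put $a_1=2$. If $k$ is listed at step $n\ge1$, put $a_{n+1}=2^{\lceil4^{-k}q_n\rceil}$, and otherwise put $a_{n+1}=1$. The number $\theta$ is computable in polynomial time: $s$ binary digits require $O(s)$ steps of the machine, and we can stop at the first partial quotient exceeding $2^s$ without writing it down.

Up to an error $O((1+\log q_n)/q_n)$, the term $t_n$ equals $4^{-k}\log2$ in the first case and $0$ in the second. Hence $B(\theta)$ differs from $\log2\sum_{k\in\mathcal A}4^{-k}$ by a computable number. So $B(\theta)$ is Turing equivalent to $\mathcal A$, and by the Main Theorem so is $J(P_\theta)$.

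For the example with a Herman ring, take an integer $b>3$ and let
$$f(z)=e^{2\pi i\tau}z^2\,\frac{z-b}{1-bz}=e^{2\pi i\tau}z\,\frac{1-z/b}{1-1/(bz)}.$$
This map restricts to a diffeomorphism of the unit circle. Its rotation number is a computable nondecreasing function of $\tau$, which takes the irrational value $\theta$ at exactly one point. We choose $\tau$ to be this point, which is then computable.

As $b\to\infty$, the lift of $f$ under $z=e^{2\pi i\ze}$ converges to $\ze\mapsto\ze+\theta$, uniformly on the strip $|\im\ze|<200T_1(\theta)+1$. For large $b$, Lemma \ref{lem:kam} applies with $\ell=1$ and a real orbit. So the unit circle lies in the Fatou set, and hence in a rotation domain. The circle separates the superattracting fixed points $0$ and $\infty$, so this domain is a Herman ring. The two fixed points and the ring exhaust Shishikura's bound $2\deg f-2=4$, and there are no other cycles of rotation domains. Thus $B(f)=B(\theta)$, and $J(f)$ is Turing equivalent to $\mathcal A$.
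\end{proof}

\end{document}
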